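\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{enumerate}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{claim}{Claim}
\numberwithin{equation}{section}\numberwithin{theorem}{section}
\allowdisplaybreaks
\DeclareMathOperator{\dist}{dist}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathcal H}
\newcommand{\MM}{\mathcal M}
\newcommand{\bA}{\mathbf A}

\begin{document}
\title[Regularity for the Allen--Cahn mean curvature]{Allard regularity and Calder\'on--Zygmund estimates for the Allen--Cahn mean curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We consider the inhomogeneous Allen--Cahn equation in $\R^{n+1}$. We prove that the Allen--Cahn mean curvature controls the full diffuse second fundamental form in $L^q$, uniformly in $\e$, for every $n$ and every $1<q<\infty$, provided the energy density stays below a threshold determined by minimal cones. For $q<3$ the threshold is $2$ in all dimensions, and this is sharp. For $q>n$, $q\geq2$, we deduce a diffuse version of Allard's regularity theorem. In $\R^3$ we deduce a global $L^2$ curvature estimate for phase fields whose diffuse Willmore energy is below $8\pi$.
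\end{abstract}
\maketitle

\section{Introduction}
Let $\Omega\subset\R^{n+1}$ be open, $n\geq1$, and let $u_\e\in W^{1,2}(\Omega)$ be a weak solution of
\begin{align}\label{AC}
\e\Delta u_\e-\frac{W'(u_\e)}{\e}=f_\e,\qquad W(t)=\frac{(1-t^2)^2}{2}.
\end{align}
Its energy measure and its discrepancy are
\begin{align*}
d\mu_\e=\left(\frac{\e|\nabla u_\e|^2}{2}+\frac{W(u_\e)}{\e}\right)dy,\qquad \xi_\e=\frac{\e|\nabla u_\e|^2}{2}-\frac{W(u_\e)}{\e}.
\end{align*}
Let $\sigma=\frac43$ be the energy of the one dimensional solution $g=\tanh$. Then $\sigma^{-1}\mu_\e$ is a diffuse area, and $f_\e/(\e|\nabla u_\e|)$ is the corresponding mean curvature.

When $f_\e=0$, Hutchinson--Tonegawa \cite{HT00} proved that the diffuse areas converge to a stationary integral varifold. R\"oger--Sch\"atzle \cite{RS06} obtained integral limits in $\R^2$ and $\R^3$ from a bound on $\e^{-1}\int f_\e^2$. Nguyen--Wang \cite{NW24} obtained them in higher dimensions from the bound
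\begin{align}\label{NWbound}
\int_\Omega\left(\frac{|f_\e|}{\e|\nabla u_\e|}\right)^q\e|\nabla u_\e|^2\leq\Lambda_0,\qquad q>n.
\end{align}
These are diffuse versions of the compactness theorem of Allard \cite{All72}, and they describe the limit. The other half of Allard's theory, regularity, asks for estimates on the transition layers themselves which are uniform in $\e$. For $f_\e=0$ such estimates are due to Caffarelli--C\'ordoba \cite{CC06}, Savin \cite{Sav09} and K.~Wang \cite{Wan17}, and at second order to Wang--Wei \cite{WW19}. See \cite{NW20,NW26} for exact solutions of the Allen--Cahn flow and of the Abelian Yang--Mills--Higgs equations. A regularity theorem under \eqref{NWbound} is announced in \cite{NW24} as a motivation for that hypothesis. We know of no proof in the literature.

In this paper we prove such a theorem. It follows from a second order estimate which also holds for $q\leq n$, where the layers need not be graphs at any fixed scale. Following Bellettini--Mugnai \cite{BM10}, we define the diffuse second fundamental form
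\begin{align*}
\bA_\e=\e\nabla^2u_\e-\frac{W'(u_\e)}{\e}\,\nu_\e\otimes\nu_\e,\qquad\nu_\e=\frac{\nabla u_\e}{|\nabla u_\e|},
\end{align*}
where $\nu_\e$ is any unit vector at critical points. The trace of $\bA_\e$ is $f_\e$. Also $|\bA_\e|\geq\e|\nabla u_\e||\nabla\nu_\e|$, so $\bA_\e$ controls the curvature of the level sets. We show that the trace controls the whole tensor.

Some bound on the density is necessary for this. Call an integral varifold \emph{cyclic} if its associated mod $2$ flat chain has no boundary. Let $\omega_k$ be the volume of the unit ball of $\R^k$, and put
\begin{align*}
\Theta_k=\inf_V\lim_{r\to\infty}\frac{\|V\|(B_r)}{\omega_kr^k}.
\end{align*}
Here $V$ runs over the nonzero stationary cyclic integral $k$-varifolds in $\R^{k+1}$ other than multiplicity one hyperplanes. These constants satisfy (see Lemma \ref{Values})
\begin{align}\label{ThetaValues}
\Theta_1=\Theta_2=2,\qquad\Theta_3=\frac\pi2,\qquad1<\Theta_{k+1}\leq\Theta_k.
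\end{align}

\begin{theorem}[Calder\'on--Zygmund estimate]\label{main}
Let $1<q<\infty$, $k=\min\{n,\lfloor q\rfloor\}$ and $\Theta<\Theta_k$. Let $u_\e$ satisfy \eqref{AC} in $B_1\subset\R^{n+1}$ with $0<\e\leq1$ and $f_\e\in L^q(B_1)$. Assume
\begin{enumerate}
\item $\|u_\e\|_{L^\infty(B_1)}\leq c_0$;
\item $\mu_\e(B_r(y))\leq\Theta\sigma\omega_nr^n$ whenever $B_r(y)\subset B_1$ and $r\geq K\e$.
\end{enumerate}
Then, with $C$ depending only on $n,q,\Theta,c_0,K$,
\begin{align}\label{CZ}
\frac1\e\int_{B_{1/2}}\left(|\bA_\e|^q+|\xi_\e|^q\right)\leq C\left(1+\frac1\e\int_{B_1}|f_\e|^q\right).
\end{align}
\end{theorem}

No smallness of $f_\e$, stability or graphicality is assumed. For $q<3$, and so for the Willmore exponent $q=2$, the condition is $\Theta<2$ in every dimension. The threshold is sharp whenever $k\leq3$. In general it is the largest one that works for all exponents in $(1,q]$; see Remark \ref{Sharp}. For varifolds, second order regularity near unit density was proved for $q>n$ by Duggan \cite{Dug86}, and for $q=n=2$ by Bi--Zhou \cite{BZ22}.

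When $q>n$ it is enough to bound the energy in a single ball.

\begin{theorem}[Allard regularity]\label{Allard}
Let $q>n$, $q\geq2$, $\alpha=1-\frac nq$, $\Theta<\Theta_n$, $c_0\geq1$ and $0<t_0<1$. There are $\delta,\e_0,\theta,C>0$, depending only on these data, with the following property. Let $u_\e$ satisfy \eqref{AC} in $B_1\subset\R^{n+1}$ with $\e\leq\e_0$. Assume
\begin{enumerate}
\item $\mu_\e(B_1)\leq\Theta\sigma\omega_n$;
\item $\|u_\e\|_{L^\infty(B_1)}\leq c_0$ and $|u_\e(0)|\leq t_0$;
\item $|f_\e|\leq\delta+\zeta_\e(1+\e|\nabla u_\e|)^{1-\frac2q}$ for some $\zeta_\e\geq0$ with $\frac1\e\int_{B_1}\zeta_\e^q\leq\delta^q$.
\end{enumerate}
Then, after a rotation, the following hold in $\mathcal C=B^n_\theta\times(-\theta,\theta)$.
\begin{enumerate}[(a)]
\item There is a function $h$ with $\|h\|_{W^{2,q}(B_\theta^n)}\leq C$ and
\begin{align*}
\left|u_\e(y)-\tanh\left(\frac{y_{n+1}-h(y')}{\e\sqrt{1+|\nabla h(y')|^2}}\right)\right|\leq C\e^\alpha,\qquad y=(y',y_{n+1})\in\mathcal C.
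\end{align*}
\item Let $1\leq\Lambda\leq\delta\e^{-\alpha}$. For all $t\in[-t_0,t_0]$ outside a set of measure at most $C\Lambda^{-q}$, the level set $\{u_\e=t\}\cap\mathcal C$ is the graph of a function $h_t$ with $\|h_t\|_{C^{1,\alpha}(B^n_\theta)}\leq C\Lambda$.
\item If $q>n+1$, every level set with $|t|\leq t_0$ is a graph, and $\|h_t\|_{C^{1,1-(n+1)/q}(B^n_\theta)}\leq C$.
\end{enumerate}
\end{theorem}

Condition (3) makes the bounded solution $u_\e$ continuous. It holds under \eqref{NWbound} with $\Lambda_0\leq\delta^q$. It also holds if $\e^{-1}\int|f_\e|^q\leq\delta^q$, or if $\|f_\e\|_{L^\infty}\leq\delta$. All three bounds improve when a small ball is rescaled to unit size. The exceptional levels in (b) cannot be avoided when $q<n+1$, by Remark \ref{Exceptional}.

In $\R^3$ the density bound can be replaced by a bound on the diffuse Willmore energy $\mathcal W_\e(u_\e)=\frac1{4\sigma\e}\int f_\e^2$. With this normalisation a round sphere has limiting energy $4\pi$.

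\begin{theorem}\label{Willmore}
For every $\delta>0$ there is $C(\delta)$ with the following property. If $\e>0$ and $u_\e\in W^{2,2}_{loc}(\R^3)$ satisfies $\mu_\e(\R^3)<\infty$ and $\mathcal W_\e(u_\e)\leq8\pi-\delta$, then
\begin{align*}
\int_{\R^3}\left(|\bA_\e|^2+\xi_\e^2\right)\leq C(\delta)\int_{\R^3}f_\e^2.
\end{align*}
\end{theorem}

For the standard phase fields of a closed embedded surface, this and the Gauss--Bonnet theorem give back the genus bound of Kuwert--Li--Sch\"atzle \cite{KLS10}. Every genus occurs with Willmore energy below $8\pi$ \cite{Kus89}, so the theorem fails for $\delta=0$.

Theorem \ref{main} also gives a stability estimate, linear in the error, for the one dimensional symmetry theorems of Savin and Wang.

\begin{corollary}
Let $q>n$ and $\Theta<\Theta_n$. Let $u_1$ satisfy \eqref{AC} in $\R^{n+1}$ with $\e=1$ and $f_1\in L^q$. Suppose $|u_1|\leq c_0$ and $\mu_1(B_r(y))\leq\Theta\sigma\omega_nr^n$ for all $y$ and all $r\geq K$. Then
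\begin{align*}
\|\bA_1\|_{L^q(\R^{n+1})}+\|\xi_1\|_{L^q(\R^{n+1})}\leq C\|\Delta u_1-W'(u_1)\|_{L^q(\R^{n+1})}.
\end{align*}
\end{corollary}
\begin{proof}
Theorem \ref{main} for $u_1(R\,\cdot)$ with $\e=1/R$ gives
\begin{align}\label{CZscaled}
\int_{B_{R/2}}(|\bA_1|^q+|\xi_1|^q)\leq C\int_{B_R}|f_1|^q+CR^{n-q}.
\end{align}
Let $R\to\infty$.
\end{proof}

The proof is organised as follows. Section \ref{sec:prelim} fixes notation and states the results we quote. One of them is the Liouville theorem of \cite{Wan17}, which we do not reprove. In Section \ref{sec:nodal} we study the nodal set of a mollification of $u_\e$. We show that its curvature measures the distance of $u_\e$ from the one dimensional solutions, and that its mean curvature is bounded by $f_\e$ and a small multiple of that distance. Section \ref{sec:curvature} contains the main step. A two point estimate replaces the missing graph structure, and allows a good-$\lambda$ argument in the manner of Fefferman--Stein \cite{FS72} and Caffarelli \cite{Caf89}. In Section \ref{sec:threshold} we raise the threshold from $\Theta_n$ to $\Theta_k$ and prove Theorem \ref{main}. Section \ref{sec:discrepancy} estimates the errors in the monotonicity formula. Sections \ref{sec:regularity} and \ref{sec:willmore} prove Theorems \ref{Allard} and \ref{Willmore}.

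\section{Preliminaries and notations}\label{sec:prelim}
We write $N=n+1$. Balls are open. We may assume $c_0\geq1$ and $K\geq2$. Constants $c,C$ depend only on the data of the statement being proved, unless we say otherwise. In compactness arguments these data are fixed, the index of the sequence is suppressed, and we pass to subsequences without comment. We use the following known results.
\begin{enumerate}[(A)]
\item (Allard \cite{All72}, White \cite{Whi09}.) Suppose a sequence of integral varifolds has locally bounded mass, and that the first variations and the masses of the mod $2$ boundaries tend to zero locally. Then a subsequence converges to a stationary cyclic integral varifold.
\item (Hutchinson--Tonegawa \cite[Theorem 1]{HT00}.) Let $u_\e$ be uniformly bounded solutions of \eqref{AC} with $f_\e=0$, $\e\to0$ and locally bounded energy. Then $\sigma^{-1}\mu_\e$ subconverges to the weight of a stationary integral varifold. Its density is odd almost everywhere on the reduced boundary of the limit phase and even almost everywhere else. In particular it is cyclic.
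\item (Modica \cite{Mod85}, Wang \cite[Section 11]{Wan17}.) A bounded entire solution of $\Delta u=W'(u)$ has $|u|\leq1$ and nonpositive discrepancy, so that $\mu_1(B_r(y))/(\sigma\omega_nr^n)$ is nondecreasing in $r$. If this ratio tends to $1$, then $u$ is a profile.
\end{enumerate}
Here a \emph{profile} is a function $g\circ\ell$ with $\ell$ affine and $|\nabla\ell|=1$.

\begin{lemma}\label{Values}
The constants $\Theta_k$ satisfy \eqref{ThetaValues}.
\end{lemma}
\begin{proof}
By monotonicity and (A) it suffices to consider cones. Allard's regularity theorem gives $\Theta_k>1$, and products with $\R$ give $\Theta_{k+1}\leq\Theta_k$. A cyclic one dimensional cone has an even number of rays, counted with multiplicity, so $\Theta_1=2$.

Now let a stationary cyclic integral cone in $\R^3$ have density less than $2$. Away from the origin its tangent cones split off a line, so they are multiplicity one planes. Its link is therefore smooth, and is a single great circle. Thus $\Theta_2=2$. In $\R^4$ the same argument shows that the link is a smooth embedded minimal surface in $S^3$. It is an equator or has area at least $2\pi^2$, the area of the Clifford torus \cite{Alm66,MN14}. Thus $\Theta_3=\pi/2$.
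\end{proof}

\begin{remark}\label{Sharp}
Take a solution in $\R^{j+1}$ which is not one dimensional, and extend it trivially to $\R^{n+1}$. The left side of \eqref{CZscaled} is at least $cR^{n-j}$, so \eqref{CZscaled} fails for $q>j$. The saddle solutions in $\R^2$ and $\R^4$ \cite{DFP92,CT10} are such examples, with densities $2$ and $\pi/2$.

If $\Theta_k<\Theta<2$, dimension reduction gives a nonflat minimal cone of dimension $j\leq k$ in $\R^{j+1}$, smooth off the origin, with density less than $\Theta$. Let $u_1$ be $\tanh$ of the signed distance $z$ to this cone, cut off to $\pm1$ where $|z|\geq c|y|$ and smoothed in the unit ball. Extend it trivially. Condition (2) of Theorem \ref{main} holds for large $K$. We have $|f_1|\leq C(1+|y|)^{-2}e^{-c|z|}$ in $\R^{j+1}$, whereas the curvature of the cone decays like $|y|^{-1}$. For $q=j$ the right side of \eqref{CZscaled} is at most $CR^{n-j}$, and the left side is at least $cR^{n-j}\log R$.
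\end{remark}

From now on we rescale to $\e=1$ and drop the subscript. Thus $\Omega=B_R$, $u\in W^{1,2}(\Omega)$, $|u|\leq c_0$ and
\begin{align*}
\Delta u-W'(u)=f\in L^1(\Omega).
\end{align*}
We extend $f$ and $\mu$ by zero, and write $\rho(y)=R-|y|$ and $[\phi](y)=\|\phi\|_{L^1(B_1(y))}$.

Let $\bar u$ solve the homogeneous equation with $|\bar u|\leq c_0$. Then $\phi=u-\bar u$ satisfies $|\Delta\phi|\leq C|\phi|+|f|$. On concentric balls in $\Omega$, and for $1<s<\infty$, the standard interior estimates give
\begin{align}
\|\phi\|_{W^{2,s}(B_1)}&\leq C_s\left(\|\phi\|_{L^1(B_2)}+\|f\|_{L^s(B_2)}\right),\label{E1}\\
\|\nabla\phi\|_{L^1(B_1)}+\|\nabla\phi\|^2_{L^2(B_1)}&\leq C\left(\|\phi\|_{L^1(B_2)}+\|f\|_{L^1(B_2)}\right).\label{E2}
\end{align}
In particular, a sequence with $f\to0$ in $L^1_{loc}$ subconverges in $W^{1,2}_{loc}$ to a solution of the homogeneous equation.

\begin{lemma}\label{Decay}
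There are $\tau,\gamma,L_0,C>0$, depending only on $n,c_0$, such that the following holds with
\begin{align*}
F(y)=\int e^{-\gamma|y-z|}|f(z)|\,dz.
\end{align*}
Let $\bar u$ be a profile or one of the constants $\pm1$. Let $U\subset\{\rho>L_0+1\}$, and let $U'$ be its $L_0$-neighbourhood. Suppose that on each ball $B_{L_0}(y)$, $y\in U$, we have $[u\mp1]\leq\tau$ and $[\bar u\mp1]\leq\tau$ for one choice of sign. Then for $y\in U$
\begin{align*}
[u-\bar u](y)\leq CF(y)+\sup_{z\in U'\setminus U}e^{-\gamma|y-z|}[u-\bar u](z).
\end{align*}
\end{lemma}
\begin{proof}
The function $\phi=u-\bar u$ solves $\Delta\phi-4\phi=f+\vartheta\phi$, where $|\vartheta|\leq C(|u\mp1|+|\bar u\mp1|)$. Fix $L_0$ so large that every solution of $\Delta\phi=4\phi$ with $[\phi]\leq1$ on $B_{L_0}$ has $[\phi](0)\leq\frac18$. For small $\tau$ and large $C$ we then have
\begin{align*}
[\phi](z)\leq\frac14\sup_{B_{L_0}(z)}[\phi]+C\|f\|_{L^1(B_{L_0+1}(z))},\qquad z\in U.
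\end{align*}
Indeed, take a sequence of counterexamples with $\tau\to0$ and $C\to\infty$, and divide $\phi$ by the supremum. The quotients converge in $L^1_{loc}$ by \eqref{E2}. Since $\vartheta\to0$ boundedly in measure, the limit solves $\Delta\phi=4\phi$, contrary to the choice of $L_0$.

Define $\gamma$ by $e^{\gamma L_0}=2$. Multiply the last inequality by $e^{-\gamma|y-z|}$ and take the supremum over $z\in U$. The factor $\frac14$ becomes at most $\frac12$, and the lemma follows.
\end{proof}

Fix a smooth radial mollifier $\varphi\geq0$ supported in $B_1$, and decrease $\tau$ so that $\tau\sup\varphi<1$. Define the transition set $T$ and the distance $d$ by
\begin{align*}
T=\{y:\rho(y)>1,\ [u-1](y)\geq\tau,\ [u+1](y)\geq\tau\},\qquad d=\dist(\cdot,T\cup\partial\Omega).
\end{align*}
By the Poincar\'e inequality, $\mu(B_1(y))\geq c$ for $y\in T$. On a connected subset of $\{\rho>1\}\setminus T$, one of the inequalities $[u\mp1]<\tau$ holds throughout. So Lemma \ref{Decay} with $\bar u=\pm1$, together with \eqref{E2}, gives
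\begin{align}\label{Wells}
\mu(B_1(y))+\min_\pm\|u\mp1\|_{L^1(B_2(y))}\leq Ce^{-\gamma d(y)}+CF(y),\qquad\rho(y)\geq2.
\end{align}
Finally, fix $L_1$ such that every profile satisfies $[g\circ\ell\mp1]\leq\tau/2$ on $\{\pm\ell\geq L_1\}$.

\section{The nodal hypersurface}\label{sec:nodal}
In this section we attach a smooth hypersurface to $u$ and compare its curvature with $f$. We fix $\Theta<\Theta_n$ and $p=\frac{1+q}2$. A large constant $L\geq10(L_0+L_1+2)$ and a small constant $\beta_0<\tau/2$ will be chosen in Lemma \ref{Area}.

Let $X$ be a maximal subset of $T\cap\{\rho>5L\}$ whose points have mutual distances at least $1$. It is finite. In this section and the next we are given a function $G$ on $X$ with $10/\rho\leq G\leq1$, and we assume
\begin{align}
\mu(B_r(y))&\leq Kr^n&&\text{for all $y$ and all $r\geq1$},\label{H1}\\
\mu(B_r(x))&\leq\Theta\sigma\omega_nr^n&&\text{for $x\in X$ and $K\leq r<1/G(x)$}.\label{H2}
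\end{align}
By \eqref{H1}, $\#(X\cap B_r(y))\leq Cr^n$ for $r\geq1$. For $w\geq0$ on $X$ put
\begin{gather*}
Mw(x)=\sup_{r\geq1}r^{-n}\sum_{X\cap B_r(x)}w,\qquad\MM_sw=\rho^{-1}\left(M((\rho w)^s)\right)^{1/s},\\
\|w\|=\Big(\sum_X(\rho w)^q\Big)^{1/q}.
\end{gather*}
By Vitali's covering lemma and interpolation, $M$ is bounded on $\ell^s(X)$ for $s>1$. Hence $w\leq\MM_1w\leq C\MM_pw$ and $\|\MM_pw\|\leq C\|w\|$. The quantities we shall estimate are
\begin{align*}
\beta(x)=\inf_\ell\|u-g\circ\ell\|_{L^1(B_{4L}(x))},\qquad E=F+G,\qquad b=\beta+E,\qquad\lambda=\MM_1b.
\end{align*}
Directly from the definition,
\begin{align}\label{Slow}
\lambda(x')\leq2(1+|x-x'|)^n\lambda(x)\qquad\text{if }|x-x'|\leq\rho(x)/2.
\end{align}

Let $v=\varphi*u$ and $\Sigma=\{v=0\}\subset T$. Call $x\in X$ \emph{good} if $\beta(x)\leq\beta_0$, and let $Z$ be the set of the remaining points of $X$. At a good point the infimum is attained by some $\ell_x$, and $|\ell_x(x)|\leq L_1$ because $x\in T$.

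We have $\varphi*(g\circ\ell)=\tilde g\circ\ell$, where $\tilde g$ is odd and $\tilde g'>0$. At a good point, $\|v-\tilde g\circ\ell_x\|_{C^3(B_{4L-1}(x))}\leq C\beta(x)$. So if $\beta_0$ is small, $\Sigma$ agrees in $B_{3L}(x)$ with a smooth graph over $\{\ell_x=0\}$, and
\begin{align}\label{Graph}
|\ell_x|+|\nu-\nabla\ell_x|+|A|\leq C\beta(x)\qquad\text{on }\Sigma\cap B_{3L}(x).
\end{align}
Here $\nu=\nabla v/|\nabla v|$, and $A$ and $H$ denote the second fundamental form and the mean curvature of $\Sigma$. For good $x$, let $\hat x$ be a nearest point of $\Sigma$ and put $a(x)=|A(\hat x)|$. Put $a=0$ on $Z$, so that $a\leq C\beta\leq C$ on $X$. Finally let
\begin{align*}
\Gamma=\Sigma\cap\{\rho>5L\}\cap\{\dist(\cdot,Z)>1\}.
\end{align*}
Every point of $\Gamma$ is within distance $1$ of a good point. Hence $\Gamma$ is a smooth hypersurface, and $\HH^n(\Gamma\cap B_r(y))\leq Cr^n$ for all $r>0$.

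\begin{lemma}\label{Area}
The constants $L,\beta_0$ can be chosen, depending only on $n,c_0,\Theta$, so that for some $\Theta'<\Theta_n$ and some $K'$
\begin{align*}
\HH^n(\Gamma\cap B_r(x))\leq\Theta'\omega_nr^n\qquad\text{for $x\in X$ and $K'\leq r\leq1/(2G(x))$}.
\end{align*}
\end{lemma}
\begin{proof}
Given $\eta>0$, take $L$ large and then $\beta_0$ small. Lower semicontinuity of the energy in $L^1$ gives $\mu(B_L(y))\geq(1-\eta)\sigma\omega_nL^n$ for $y\in\Gamma$. By \eqref{Graph}, $\HH^n(\Gamma\cap B_L(z))\leq(1+\eta)\omega_nL^n$ for every $z$. Integrate the first inequality over $y\in\Gamma\cap B_r(x)$ and use Fubini's theorem. This gives
\begin{align*}
(1-\eta)\sigma\HH^n(\Gamma\cap B_r(x))\leq(1+\eta)\mu(B_{r+L}(x)).
\end{align*}
Now apply \eqref{H2}.
\end{proof}

The next lemma compares $\Gamma$ at two points which are not known to be joined inside $\Gamma$. It combines the counting of sheets in \cite[Section 6]{All72} with weights depending on the normal, as in Hutchinson \cite{Hut86}. Put
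\begin{align*}
I_s(x)=\int_1^sr^{-n}\sum_{X\cap B_r(x)}b\ dr.
\end{align*}

\begin{lemma}[Two point estimate]\label{TwoPoint}
There are $C_1,c_1>0$ with the following property. Let $x_1,x_2\in X$ and $s\geq C_1(1+|x_1-x_2|)$. Suppose $sG(x_i)\leq1$ and $I_s(x_i)\leq\iota\leq c_1$ for $i=1,2$. Then any $y_i\in\Sigma\cap B_L(x_i)$ belong to $\Gamma$, and
\begin{gather*}
\HH^n(\Gamma\cap B_r(y_i))\geq(1-C\iota)\omega_nr^n\qquad\text{for }r\leq s/4,\\
|\nu(y_1)-\nu(y_2)|\leq C\iota,\qquad|\nu(y_1)\cdot(y_2-y_1)|\leq C\iota s.
\end{gather*}
\end{lemma}
\begin{proof}
Take $C_1\geq20L$. We have $\rho(x_i)\geq10s$, and $b\leq C\iota$ on $X\cap B_{10L}(x_i)$. So these points of $X$ are good. Let $\chi=\min\{1,(\dist(\cdot,Z)-2)_+\}$. Then $y_i\in\Gamma$ and $\chi=1$ on $B_1(y_i)$. By \eqref{Graph}, and since $\beta>\beta_0$ on $Z$,
\begin{align*}
\int_0^{s/4}\varrho^{-n}\int_{\Gamma\cap B_\varrho(y_i)}(|A|+|\nabla\chi|)\,d\varrho\leq C\iota.
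\end{align*}
Let $\psi:\Gamma\to[0,1]$ be locally Lipschitz and $r\leq s/4$. The weighted monotonicity formula \cite[Section 18]{Sim83}, applied to $\chi\psi$, gives
\begin{align}\label{MeanValue}
\psi(y_i)\leq\frac1{\omega_nr^n}\int_{\Gamma\cap B_r(y_i)}\psi+C\iota+C\int_0^r\varrho^{-n}\int_{\Gamma\cap B_\varrho(y_i)}|\nabla^\Gamma\psi|\,d\varrho.
\end{align}
Taking $\psi=1$ proves the area bound.

Now let $r=s/4$, let $\nu_i=\nu(y_i)$, and for a large constant $P$ put
\begin{align*}
\psi_i(y)=\left(1-\frac{|\nu(y)-\nu_i|}{P\iota}-\frac{|\nu_i\cdot(y-y_i)|}{P^2\iota r}\right)_+.
\end{align*}
Where $\psi_i>0$, the tangential part of $\nu_i$ has length at most $P\iota$. Hence $|\nabla^\Gamma\psi_i|\leq|A|/(P\iota)+1/(Pr)$. By \eqref{MeanValue}, the set $\Gamma\cap B_r(y_i)\cap\{\psi_i>0\}$ has area at least $(1-C\iota-C/P)\omega_nr^n$.

Both of these sets lie in $B_{r+|x_1-x_2|+L}(x_1)$. Since $\Theta'<2$, Lemma \ref{Area} shows that they intersect if $C_1$ and $P$ are large and $c_1$ is small. The remaining inequalities follow from the triangle inequality at a common point.
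\end{proof}

We have $G\leq\lambda$, and $I_s(x)\leq2s\lambda(x)$ for $s\leq\rho(x)/2$. Suppose $\lambda(x_i)\leq\Lambda$ and $\Lambda(1+|x_1-x_2|)\leq c$. Then for $y_i\in\Sigma\cap B_L(x_i)$
\begin{align}\label{Whitney}
|\nu(y_1)-\nu(y_2)|\leq C\Lambda|y_1-y_2|,\qquad|\nu(y_1)\cdot(y_2-y_1)|\leq C\Lambda|y_1-y_2|^2.
\end{align}
This follows from the lemma if $|y_1-y_2|\geq1$, and from \eqref{Graph} otherwise. Similarly,
\begin{align}\label{Lower}
\HH^n(\Gamma\cap B_r(\hat x))\geq(1-C\lambda(x)r)\omega_nr^n\qquad\text{for }1\leq r\leq c/\lambda(x).
\end{align}

\begin{lemma}\label{OneSheet}
There is $\lambda_0>0$ with the following property. Let $x\in X$ have $\lambda(x)\leq\lambda_0$, and put $D=\lambda(x)^{-1/(n+3)}$. Then each point of $\{\ell_x=0\}\cap B_{3D}(x)$ is within distance $L$ of $X$, and for $y\in B_D(x)$
\begin{align*}
[u-g\circ\ell_x](y)\leq C\lambda(x)(1+|y-x|)^{n+2}e^{-\gamma|\ell_x(y)|/2}+CF(y).
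\end{align*}
\end{lemma}
\begin{proof}
Note that $\rho(x)\geq10/\lambda(x)$ is much larger than $D$. Let $x'\in X\cap B_{5D}(x)$. By \eqref{Slow} we may apply \eqref{Whitney} to $\hat x$ and $\hat x'$ with $\Lambda=2(1+|x-x'|)^n\lambda(x)$. Together with \eqref{Graph} this gives
\begin{align}\label{Chain}
\sup_{B_{4L}(x')}|\ell_x-\ell_{x'}|+\|u-g\circ\ell_x\|_{L^1(B_{4L}(x'))}\leq C\lambda(x)(1+|x-x'|)^{n+2}.
\end{align}
The right side is at most $C/D$. Therefore $T\cap B_{4D}(x)\subset\{|\ell_x|\leq L_1+2\}$.

On the convex sets $B_{4D}(x)\cap\{\pm\ell_x>L_1+2\}$ we have $[u\mp1]<\tau$, because this holds at their points near $x$. So every segment in $B_{4D}(x)$ which joins these two sets meets $T$. It follows that every $z\in B_{3D}(x)$ with $|\ell_x(z)|\leq L_0+L_1+2$ is within distance $L$ of $X$. By \eqref{Chain}, such $z$ satisfy $[u-g\circ\ell_x](z)\leq C\lambda(x)(1+|z-x|)^{n+2}$.

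Apply Lemma \ref{Decay} with $U=B_{2D}(x)\cap\{|\ell_x|>L_0+L_1+2\}$ and $y\in U\cap B_D(x)$. The points $z$ just considered have $|y-z|\geq|\ell_x(y)|-C$, and they contribute the stated bound. The other points of $U'\setminus U$ have $|y-z|\geq D$. They contribute at most $Ce^{-\gamma D}\leq C\lambda(x)e^{-\gamma D/2}$.
\end{proof}

\begin{lemma}\label{Liouville}
Along any sequence with $x\in X$ and $E(x)\to0$, the functions $u(x+\cdot)$ subconverge in $W^{1,2}_{loc}$ to a profile.
\end{lemma}
\begin{proof}
We have $\rho(x)\to\infty$ and $f(x+\cdot)\to0$ in $L^1_{loc}$. So the limit is a bounded entire solution. It is not $\pm1$, since $x\in T$. Its energy ratios are at most $\Theta$ by \eqref{H2}. By (B) and (C), its blow-downs are nonzero stationary cyclic integral varifolds with density less than $\Theta_n$ at infinity. They are therefore multiplicity one hyperplanes, and (C) applies.
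\end{proof}

\begin{proposition}\label{Linear}
There is $C_2$, and for each $\eta\in(0,1)$ there is $C_\eta$, such that the function $e_\eta=\eta\lambda+C_\eta(F+G^p)$ has the following properties at every $x\in X$:
\begin{enumerate}[(i)]
\item $\beta(x)-C_2a(x)\leq e_\eta(x)$;
\item $|H(y)|+\big||A(y)|-a(x)\big|\leq e_\eta(x)$ for $y\in\Gamma\cap B_L(x)$;
\item $|a(x')-a(x)|\leq e_\eta(x)$ for $x'\in X\cap B_{1/\eta}(x)$.
\end{enumerate}
\end{proposition}
\begin{proof}
Fix $\eta$, and suppose that one of the inequalities fails along a sequence with $C_\eta\to\infty$. The left sides are at most $C\sup\beta$, where the supremum is taken over $X\cap B_{L+1+1/\eta}(x)$. As $\beta$ is bounded, $E(x)\to0$. By Lemma \ref{Liouville} the supremum tends to zero, so $\lambda:=\lambda(x)\to0$. By \eqref{Slow} the supremum is $O(\lambda)$, so $F(x)=o(\lambda)$.

Choose coordinates with $\ell_x(y)=y_N$ and with $x$ on the $y_N$-axis. By Lemma \ref{OneSheet} and \eqref{E2}, the functions $(u-g(y_N))/\lambda$ converge in $L^1_{loc}$ to a solution $\phi$ of
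\begin{align*}
\Delta\phi=W''(g(y_N))\phi,\qquad[\phi](y)\leq C(1+|y|)^{n+2}e^{-\gamma|y_N|/2}.
\end{align*}
The derivatives of $\phi$ satisfy similar bounds. The operator $-\partial_N^2+W''(g)$ on $L^2(\R)$ has kernel spanned by $g'$, and the rest of its spectrum lies in $[3,\infty)$. Write $\phi=P(y')g'(y_N)+\phi^\perp$, with $\phi^\perp$ orthogonal to $g'$ on each vertical line. Then $P$ is harmonic. The function $w(y')=\int(\phi^\perp)^2dy_N$ satisfies $\Delta w\geq6w$ and has polynomial growth, so it vanishes. Thus $\phi=Pg'$.

By the mean value property, $\varphi*\phi=P\tilde g'$. Hence $(v-\tilde g(y_N))/\lambda\to P\tilde g'$ smoothly on compact sets. So $\Sigma$ is locally the graph of a function $h$ with $h/\lambda\to-P$ in $C^2_{loc}$. By \eqref{Graph} and the definition of $\lambda$, we get $\int_{B^n_r}|\nabla^2P|\leq Cr^n$ for all $r\geq1$. Therefore $\nabla^2P$ is a constant trace free matrix $S$.

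It follows that $H=o(\lambda)$ and $|A|=\lambda|S|+o(\lambda)$ on compact sets. So the left sides of (ii) and (iii) are $o(\lambda)$. Next compare $u$ with the profile which vanishes on $\{y_N=-\lambda(P(0)+\nabla P(0)\cdot y')\}$ and increases in $y_N$. This gives $\beta(x)\leq C_2\lambda|S|+o(\lambda)$ with $C_2=C_2(n,L)$. So the left side of (i) is at most $o(\lambda)$. This is a contradiction.
\end{proof}

\section{Curvature bounds}\label{sec:curvature}
In this section we prove $\|b\|\leq C\|E\|$. We first record a local form of the maximal inequality. Splitting $w$ into its parts inside and outside $B_{2r}(x)$ gives $\sum_{X\cap B_r(x)}(Mw)^p\leq Cr^nM(w^p)(x)$. Hence
\begin{align}\label{LocalMax}
\sum_{X\cap B_r(x)}\lambda^p\leq Cr^n(\MM_pb(x))^p,\qquad1\leq r\leq\rho(x)/2.
\end{align}

\begin{lemma}\label{Limit}
Fix $Q\geq1$. Consider a sequence with $x\in X$, $t\to0$, $t\rho(x)\to\infty$, $\MM_pb(x)\leq Qt$ and $\MM_pF(x)=o(t)$. Then the hypersurfaces $t(\Gamma-x)$ subconverge to a nonzero stationary cyclic integral varifold.
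\end{lemma}
\begin{proof}
Let constants depend on $Q$, and put $r=J/t$ with $J$ fixed. By Proposition \ref{Linear}(ii) and \eqref{LocalMax},
\begin{align*}
\int_{\Gamma\cap B_r(x)}|H|\leq\big(C\eta t+C_\eta(o(t)+Ct^p)\big)r^n
\end{align*}
for every $\eta$. So this integral is $o(r^{n-1})$. Also $\#(Z\cap B_{2r}(x))\leq Ct^pr^n=o(r^{n-1})$, since $p>1$.

For $z\in Z$, use the coarea formula to choose $r_z\in(2,3)$ with $\HH^{n-1}(\Gamma\cap\partial B_{r_z}(z))\leq C$. Remove the balls $B_{r_z}(z)$ from $\Gamma$. In $B_r(x)$ this removes area $o(r^n)$. What remains is a closed set of finite perimeter in $\Gamma$, whose perimeter in $B_r(x)$ is $o(r^{n-1})$. Now apply (A). The limit is nonzero by \eqref{Lower}.
\end{proof}

\begin{proposition}\label{GoodLambda}
For every $Q\geq1$ and $\eta>0$ there is $\delta>0$ with the following property. Suppose $x\in X$ and $t>0$ satisfy
\begin{align}\label{GoodHyp}
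a(x)\geq t,\qquad\MM_pb(x)\leq Qt,\qquad\MM_pE(x)\leq\delta t.
\end{align}
Then there is $r\leq\rho(x)/2$ such that
\begin{align*}
\#\big(\{a\geq t\}\cap B_r(x)\big)\leq\eta\,\#\big(\{a\geq t/8\}\cap B_r(x)\big).
\end{align*}
\end{proposition}
\begin{proof}
Consider a sequence of counterexamples with $\delta\to0$, and let constants depend on $Q$. Since $t\leq C\beta(x)\leq C$, we have $E(x)\to0$. Lemma \ref{Liouville} then gives $t\to0$. Also $10/\rho(x)\leq G(x)=o(t)$. Let $e=\inf_{\eta'}e_{\eta'}$. By \eqref{LocalMax} and \eqref{GoodHyp}, uniformly for $1\leq r\leq\rho(x)/2$,
\begin{align}\label{Sums}
\sum_{X\cap B_r(x)}\lambda^p\leq Ct^pr^n,\qquad\sum_{X\cap B_r(x)}e^p=o(t^pr^n).
\end{align}

By Lemma \ref{Area}, the varifold given by Lemma \ref{Limit} has density at most $\Theta'<\Theta_n$ at infinity. So it is a hyperplane. Hence there are hyperplanes $\Pi$ with $\int_{\Gamma\cap B_{1/t}(x)}\dist(\cdot,\Pi)=o(t^{-n-1})$. Choose powers of two $r_*\to\infty$ such that $tr_*\to0$ so slowly that
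\begin{align}\label{Top}
\int_{\Gamma\cap B_{1/t}(x)}\dist(\cdot,\Pi)=o(tr_*^{n+2}).
\end{align}
Let $\bar a_r$ be the average of $a$ over $X\cap B_r(x)$. By \eqref{Lower}, this set has at least $cr^n$ points when $1\leq r\leq r_*$.

\begin{claim}
For every sequence of radii $r\in[1,r_*]$ we have $\sum_{X\cap B_r(x)}|a-\bar a_r|=o(tr^n)$. Moreover $\bar a_{r_*}=o(t)$.
\end{claim}
\begin{proof}[Proof of Claim]
If $r$ stays bounded, use Proposition \ref{Linear}(iii). So let $r\to\infty$. Choose coordinates with $\hat x=0$ and $\nu(0)=e_N$. Fix large numbers $P$ and $J$, on which the constants $C$ will not depend, and put
\begin{align*}
X_J=X\cap B_{2Pr}\cap\{\lambda\leq Jt\},\qquad\Gamma_J=\Sigma\cap\bigcup_{x'\in X_J}B_L(x')\subset\Gamma.
\end{align*}
Then $x\in X_J$. Since $tr\to0$, any two points of $\Gamma_J$ satisfy \eqref{Whitney} with $\Lambda=Jt$. So $\Gamma_J$ is the graph of a function $h$ over an open set $U\subset\R^n$, and $|\nabla h|=o(1)$. By Whitney's extension theorem, $h$ extends to a $C^{1,1}$ function on $\R^n$ with $|\nabla^2h|\leq CJt$.

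By \eqref{Sums}, the set $(\Gamma\setminus\Gamma_J)\cap B_{Pr}$ has area at most $CJ^{-p}(Pr)^n$. The lower bound \eqref{Lower} therefore gives
\begin{align*}
|B^n_{Pr}\setminus U|\leq(CJ^{-p}+o(1))(Pr)^n.
\end{align*}
On $U$ we have $|\nabla^2h|=(1+o(1))|A|$ and $|\Delta h|\leq|H|+o(1)|A|$. Let $s=\frac{1+p}2$. Using \eqref{Graph}, Proposition \ref{Linear}(ii) and \eqref{Sums}, we obtain
\begin{align*}
\int_{B^n_{Pr}}|\nabla^2h|^p\leq Ct^p(Pr)^n,\qquad\int_{B^n_{Pr}}|\Delta h|^s\leq(CJ^{s-p}+o(1))t^s(Pr)^n.
\end{align*}

Let $h_0$ be the harmonic function on $B^n_{Pr}$ with the boundary values of $h$, and let $S=\nabla^2h_0(0)$. We use the classical $W^{2,s}$ estimate for $h-h_0$ and the interior estimates for $h_0$. They give $|S|\leq Ct$ and
\begin{align}\label{Hessian}
\int_{B^n_{2r}}|\nabla^2h-S|\leq(C\varpi+o(1))tr^n,\qquad\varpi=P^{-1}+P^nJ^{1-p/s}.
\end{align}

For $x'\in X_J\cap B_r(x)$, the pieces $\Sigma\cap B_L(x')$ have area at least $c$, have bounded overlap, and project into $B_{2r}^n$. On each of them $|A|$ differs from $a(x')$ by at most $e(x')$. Over the points of $X\cap B_r(x)$ outside $X_J$, the sum of $a+|S|$ is at most $CJ^{1-p}tr^n$, by \eqref{Sums}. Consequently
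\begin{align}\label{Osc}
\sum_{X\cap B_r(x)}\big|a-|S|\big|\leq(C\varpi+o(1))tr^n.
\end{align}
We can make $\varpi$ arbitrarily small by choosing first $P$ and then $J$ large. This proves the first assertion.

Now let $r=r_*$ and let $\varpi$ be small. By \eqref{Top}, the graph of $h$ is within $o(tr^2)$ of $\Pi$ over at least three quarters of $B^n_{2r}$. Since $h=o(r)$ there, $\Pi$ is the graph of an affine function with slope $o(1)$. By \eqref{Hessian} and the Poincar\'e inequality, $h$ is within $(C\varpi+o(1))tr^2$ of a quadratic polynomial with Hessian $S$ on at least three quarters of $B^n_{2r}$. Hence some quadratic polynomial with Hessian $S$ is bounded by $(C\varpi+o(1))tr^2$ on half of $B^n_{2r}$. This forces $|S|\leq(C\varpi+o(1))t$, and \eqref{Osc} gives the second assertion.
\end{proof}

The claim holds for every sequence of radii, so it holds uniformly in $r$. In particular $|\bar a_{2r}-\bar a_r|=o(t)$ uniformly for $1\leq r\leq r_*/2$. We have $\bar a_1=a(x)\geq t$ and $\bar a_{r_*}=o(t)$. So some dyadic $r\leq r_*$ has $t/4\leq\bar a_r\leq t/2$. By the claim, $t/8\leq a<t$ at all but a fraction $o(1)$ of the points of $X\cap B_r(x)$. This is a contradiction.
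\end{proof}

\begin{theorem}\label{Core}
Assume \eqref{H1} and \eqref{H2} with $\Theta<\Theta_n$. Then
\begin{align}\label{CoreDiscrete}
\|\lambda\|\leq C\|b\|\leq C(\|F\|+\|G\|).
\end{align}
If $f\in L^q(\Omega)$ and $R$ is larger than a constant, then also
\begin{align}\label{CoreIntegral}
\int_{B_{2R/3}}(|\bA|^q+|\xi|^q)\leq C\int_\Omega|f|^q+CR^{-q}\|G\|^q+Ce^{-cR}.
\end{align}
\end{theorem}
\begin{proof}
For $t\in2^{\mathbb Z}$, let $Y_t$ be the set of points which satisfy \eqref{GoodHyp} and $a<2t$. By Besicovitch's theorem, $Y_t$ is covered with bounded overlap by balls given by Proposition \ref{GoodLambda}. On each ball $\rho$ varies by a factor of at most $3$. Thus
\begin{align*}
\sum_{Y_t}\rho^q\leq C\eta\sum_{\{a\geq t/8\}}\rho^q.
\end{align*}
Multiply by $t^q$ and sum over $t$. At the points which lie in no $Y_t$ we have $a\leq2Q^{-1}\MM_pb+2\delta^{-1}\MM_pE$. Therefore
\begin{align*}
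\|a\|\leq C(\eta^{1/q}+Q^{-1})\|b\|+C\delta^{-1}\|E\|,
\end{align*}
with $C$ independent of $\eta$ and $Q$. Proposition \ref{Linear}(i) gives $\|b\|\leq C_2\|a\|+C\eta\|b\|+(1+C_\eta)\|E\|$. As $X$ is finite, we can absorb $\|b\|$ by taking $\eta$ small and $Q$ large. This proves \eqref{CoreDiscrete}.

Let $\bar u$ be a profile or $\pm1$, and let $\phi=u-\bar u$. Both $\bA$ and $\xi$ vanish for $\bar u$. For a profile we have $|W'(\bar u)|\leq2|\nabla\bar u|$ and $|\nabla\bar u|\,\big|\nabla\ell-\nabla u/|\nabla u|\big|\leq2|\nabla\phi|$. So in all cases
\begin{align*}
|\bA|+|\xi|\leq C(|\nabla^2\phi|+|\nabla\phi|+|\nabla\phi|^2+|\phi|).
\end{align*}
Use \eqref{E1} and the Gagliardo--Nirenberg inequality $\|\nabla\phi\|_{L^{2q}}^2\leq C\|\phi\|_{L^\infty}\|\phi\|_{W^{2,q}}$. With $\mathfrak d(y)=\inf_{\bar u}\|u-\bar u\|_{L^1(B_2(y))}$, we get
\begin{align}\label{LocalA}
\int_{B_1(y)}(|\bA|^q+|\xi|^q)\leq C\mathfrak d(y)^q+C\int_{B_2(y)}|f|^q.
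\end{align}

Let $y\in B_{3R/4}$. If $d(y)\geq R/10$, then $\mathfrak d(y)\leq Ce^{-cR}+CF(y)$ by \eqref{Wells}. Otherwise let $x$ be a nearest point of $X$. Then $|y-x|\leq d(y)+1$ and $\rho(x)\geq R/10$, and we show that
\begin{align}\label{Far}
\mathfrak d(y)\leq Ce^{-\gamma|y-x|/4}\lambda(x)+CF(y).
\end{align}
If $\lambda(x)\leq\lambda_0$ and $|y-x|\leq D-2$, the first assertion of Lemma \ref{OneSheet} gives $|y-x|\leq|\ell_x(y)|+L$. The second assertion then gives \eqref{Far}. In the remaining cases $1\leq C\lambda(x)(1+|y-x|)^{n+3}$, and \eqref{Far} follows from \eqref{Wells}.

Finally, integrate \eqref{LocalA} over $y\in B_{3R/4}$. Using \eqref{Far}, \eqref{CoreDiscrete} and $\int F^q+\sum_XF^q\leq C\int|f|^q$, we obtain \eqref{CoreIntegral}.
\end{proof}

\section{The density threshold}\label{sec:threshold}
In this section we prove Theorem \ref{main}. If $\e$ is bounded below, \eqref{CZ} follows from the interior $W^{2,q}$ estimate and the Gagliardo--Nirenberg inequality. So let $\e$ be small, rescale, and take $\Omega=B_R$ with $R=\frac3{4\e}$. Then \eqref{H1} holds after increasing $K$. If $q\geq n$, then $k=n$ and \eqref{H2} holds with $G=10/\rho$. In this case $\|G\|^q\leq CR^n$, and \eqref{CoreIntegral} proves the theorem.

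For the rest of the section let $q<n$ and $\Theta<\Theta_k$, where $k=\lfloor q\rfloor$. Fix $s\in(q,k+1)$ and $\Theta_*\in(1,\Theta_n)$. We use the constructions of Sections \ref{sec:nodal} and \ref{sec:curvature} with $\Theta_*$ in place of $\Theta$. For $x\in X$, let $r(x)$ be the least $r\geq K$ with $\mu(B_r(x))\geq\Theta_*\sigma\omega_nr^n$, or $\infty$ if there is none. Put
\begin{align*}
G(x)=\max\{10/\rho(x),1/r(x)\}.
\end{align*}
Then \eqref{H2} holds with $\Theta_*$. By \eqref{CoreIntegral} it remains to prove
\begin{align}\label{Goal}
\|G\|^q\leq CR^q\int_\Omega|f|^q+CR^n.
\end{align}

For a measure $m$ on $\R^N$ write $\theta_m(y,r)=m(B_r(y))/(\omega_nr^n)$. Let $\mathfrak M$ consist of the measures with $\theta_m\leq\Theta$ which are of one of two kinds: weights of stationary cyclic integral varifolds, or measures $\sigma^{-1}\mu_\e$ of bounded entire solutions of \eqref{AC} with $f_\e=0$ and $\e\leq1$. For these measures $\theta_m$ is nondecreasing in $r$. By (A) and (B), if a sequence in $\mathfrak M$ is blown down by factors tending to infinity, it subconverges to a varifold in $\mathfrak M$. Put $\mathcal S_m=\{y:\theta_m(y,2)\geq\Theta_*\}$.

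\begin{lemma}\label{Cover}
There is $C_*\geq K+10$ such that for all $m\in\mathfrak M$ and $J\geq C_*$:
\begin{enumerate}[(i)]
\item $\mathcal S_m\cap\overline{B_J}$ is covered by at most $C_*J^{n-s}$ unit balls;
\item if $0\in\mathcal S_m$, then $\theta_m(y,C_*J)>\Theta_*$ for all $y\in\overline{B_J}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Consider a varifold in $\mathfrak M$. A tangent cone which splits off $\R^{n-k}$ is a multiplicity one hyperplane, because $\Theta<\Theta_k$. By Federer's dimension reduction \cite[Appendix A]{Sim83}, the closed set where the density is at least $\Theta_*$ has dimension at most $n-k-1<n-s$.

We deduce that there is $r_0$ with the following property. For every $m\in\mathfrak M$, the part of $\mathcal S_m$ in any closed ball of radius $r\geq r_0$ is covered by balls with radii $r_i\in[r/r_0,r/2]$ and $\sum r_i^{n-s}\leq r^{n-s}$. Indeed, take counterexamples with $r_0\to\infty$ and rescale the balls to unit size. By monotonicity, the limit points of the rescaled sets $\mathcal S_m$ have density at least $\Theta_*$ for the limit varifold. In the closed unit ball, the points with such density have a finite cover by open balls with $r_i\leq\frac12$ and $\sum r_i^{n-s}\leq1$. This cover also works far along the sequence, which is a contradiction. Iterating the covering until all radii lie in $[1,r_0)$ proves (i).

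For (ii), fix $\Theta_{**}\in(\Theta_*,\Theta_n)$. We have $\theta_m(0,J)\geq\Theta_{**}$ once $J$ exceeds a constant. Otherwise, blowing down a sequence of counterexamples by $\sqrt J$ would give a varifold in $\mathfrak M$ with density at least $\Theta_*>1$ at the origin and at most $\Theta_{**}<\Theta_n$ at infinity. This is impossible. Hence $\theta_m(y,C_*J)\geq(1-1/C_*)^n\Theta_{**}>\Theta_*$ if $C_*$ is large.
\end{proof}

\begin{lemma}\label{Step}
For every $Q\geq1$ and $J\geq C_*$ there is $\delta\in(0,\frac1{2J})$ with the following property. Suppose $x\in X$ and $t\in2^{\mathbb Z}$ satisfy $t\leq G(x)<2t$ and
\begin{align}\label{StepHyp}
\MM_pb(x)\leq Qt,\qquad\MM_pF(x)+\frac1{\rho(x)}\leq\delta t,\qquad\int_{B_{1/(\delta t)}(x)}F\leq\delta t^{-n}.
\end{align}
Then, with $C$ independent of $Q$ and $J$,
\begin{align*}
\#\big(\{t\leq G<2t\}\cap B_{J/t}(x)\big)\leq CJ^{-s}\,\#\big(\{G\geq t/(C_*J)\}\cap B_{J/t}(x)\big).
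\end{align*}
\end{lemma}
\begin{proof}
Consider a sequence with $\delta\to0$. It suffices to prove the inequality along a subsequence. Let $m$ be the limit of the measures $\sigma^{-1}t^n\mu(x+\cdot/t)$. We first show that $m\in\mathfrak M$. If $t$ is constant, then $u(x+\cdot)$ converges in $W^{1,2}_{loc}$ to an entire solution, and this is clear.

If $t\to0$, let $V$ be the varifold given by Lemma \ref{Limit}. We check that $m=\|V\|$. Work in a ball about $x$ whose radius is a fixed multiple of $1/t$, and fix a large $P$. By \eqref{LocalMax}, only $o(t^{-n})$ points of $X$ have $\lambda>\sqrt t$. The energy and the area within distance $10P$ of them are $o(t^{-n})$, and we discard them. At any other $x'\in X$, Lemma \ref{OneSheet} and \eqref{E2} show that $u-g\circ\ell_{x'}\to0$ in $W^{1,2}(B_{10P}(x'))$, uniformly in $x'$. In this ball $\Gamma$ approaches $\{\ell_{x'}=0\}$ smoothly. So the normal tube of radius $P$ over a piece of $\Gamma$ of unit size near $x'$ has energy $\sigma+O(e^{-P})$ times the area of the piece, up to $o(1)$. By \eqref{Wells} and \eqref{StepHyp}, the remaining energy outside these tubes is $(O(e^{-\gamma P/2})+o(1))t^{-n}$. Letting $P\to\infty$ gives $m=\|V\|$.

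Now let $x'\in X\cap B_{J/t}(x)$ satisfy $t\leq G(x')<2t$. Since $1/\rho(x')=o(t)$, we have $\frac12<tr(x')\leq1$. By the monotonicity of $\theta_m$, every limit point of $t(x'-x)$ lies in $\mathcal S_m$. By Lemma \ref{Cover}(i), there are eventually at most $CJ^{n-s}t^{-n}$ such points $x'$.

Taking $x'=x$ shows that $0\in\mathcal S_m$. By Lemma \ref{Cover}(ii), eventually $G\geq t/(C_*J)$ on all of $X\cap B_{J/t}(x)$. By monotonicity, eventually $\mu(B_{J/(4t)}(x))\geq c(J/t)^n$. With \eqref{Wells} and \eqref{StepHyp} this gives $\#(X\cap B_{J/t}(x))\geq c(J/t)^n$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We prove \eqref{Goal}. If the last inequality in \eqref{StepHyp} fails, then $\int_{B_{1/(\delta t)}(x)}F^q\geq c_\delta t^{q-N}$. By Vitali's lemma, this happens for at most $C_\delta t^{1-q}\int|f|^q$ points of $X$. Summing over dyadic $t\leq1$, such points contribute at most $C_\delta R^q\int|f|^q$ to $\|G\|^q$.

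The points at which one of the first two inequalities fails contribute at most $CQ^{-q}\|b\|^q+C_\delta(\|F\|^q+R^n)$. For the remaining points we use Lemma \ref{Step} and Besicovitch's theorem, as in the proof of Theorem \ref{Core}. They contribute at most $CJ^{q-s}\|G\|^q$. By \eqref{CoreDiscrete} and $\|F\|^q\leq CR^q\int|f|^q$, we conclude that
\begin{align*}
\|G\|^q\leq C(J^{q-s}+Q^{-q})\|G\|^q+C_\delta\left(R^q\int_\Omega|f|^q+R^n\right).
\end{align*}
Since $s>q$, taking $J$ and $Q$ large proves \eqref{Goal}.
\end{proof}

\section{Discrepancy and monotonicity}\label{sec:discrepancy}
To prove the other two theorems we must derive \eqref{H1} and \eqref{H2}, which are not assumed in this section. Let $f\in L^2(\Omega)$; here $\Omega=\R^N$ is also allowed. For balls centred at a point which we take as the origin, the almost monotonicity formula \cite[Proposition 3.1]{NW24} is
\begin{align}\label{Mono}
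\frac d{dr}\frac{\mu(B_r)}{r^n}=-\frac1{r^{n+1}}\int_{B_r}\big(\xi+(y\cdot\nabla u)f\big)+\frac1{r^{n+2}}\int_{\partial B_r}(y\cdot\nabla u)^2.
\end{align}
We need a quantitative form of Modica's inequality. Estimates of this kind appear in \cite{HT00,RS06,NW24}, and we follow their method of perturbing the potential.

\begin{lemma}\label{Modica}
If $\kappa>0$ is small, $B_{\kappa^{-2}}\subset\Omega$ and $\|f\|_{L^2(B_{\kappa^{-2}})}\leq\kappa^{N+2}$, then $\int_{B_1}\xi_+\leq C\sqrt\kappa$.
\end{lemma}
\begin{proof}
On each ball of radius $2$ in $B_{\kappa^{-2}-1}$, the function $u$ is the sum of a function bounded in $C^{1,1/2}$ and a function with $W^{2,2}$ norm at most $C\kappa^{N+2}$. Let $w=\varphi_\kappa*u$ be the mollification at scale $\kappa$. Then
\begin{align*}
|\nabla w|\leq C,\qquad\|u-w\|_{W^{1,2}(B_1)}\leq C\sqrt\kappa,\qquad\kappa^{-N}\int_{B_\kappa(y)}|u-w(y)|^2\leq C\kappa^2.
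\end{align*}
We have $\Delta w=W'(w)+\mathfrak r$, where $\mathfrak r=\varphi_\kappa*(f+W'(u))-W'(w)$. Expand $W'(u)$ about the constant $w(y)$. The constant and linear terms cancel in both $\mathfrak r(y)$ and $\nabla\mathfrak r(y)$, so $|\mathfrak r|+|\nabla\mathfrak r|\leq C\kappa$. Since $W'$ is odd and $W'(t)\geq4(t-1)$ for $t\geq1$, exponential barriers give $|w|\leq1+C\kappa$ in $B_{\kappa^{-2}/2}$.

Let $\vartheta=P\sqrt\kappa\leq1$, with $P$ to be chosen. Put $\widetilde W(t)=W(t)+\vartheta(2-t^2)$ and $\Xi=\frac12|\nabla w|^2-\widetilde W(w)$. The function $\Xi-\kappa\sqrt{1+|y|^2}$ is negative on $\partial B_{\kappa^{-2}/2}$. Suppose it has a positive interior maximum. There we have $|\nabla\Xi|\leq\kappa$, $\Delta\Xi\leq N\kappa$ and $(\widetilde W')^2\leq C\widetilde W\leq C|\nabla w|^2$. From $\nabla\Xi=\nabla^2w\nabla w-\widetilde W'\nabla w$ we get $|\nabla^2w|^2\geq(\widetilde W')^2-C\kappa$. Hence
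\begin{align*}
\Delta\Xi&=|\nabla^2w|^2+2\vartheta|\nabla w|^2-\widetilde W'W'+\nabla w\cdot\nabla\mathfrak r-\widetilde W'\mathfrak r\\
&\geq2\vartheta(2\widetilde W-w\widetilde W')-C\kappa=2\vartheta(1-w^4)+8\vartheta^2-C\kappa\geq(8P^2-C)\kappa.
\end{align*}
Here $C$ does not depend on $P$, so this is impossible for large $P$. Thus $\frac12|\nabla w|^2-W(w)\leq C\sqrt\kappa$ in $B_1$, and the lemma follows.
\end{proof}

Define
\begin{align*}
\Phi(y)=\int e^{-\gamma|y-z|}\|f\|_{L^2(B_2(z))}\,dz,\qquad\mathcal N_\kappa=\{y:\|f\|_{L^2(B_{\kappa^{-2}}(y))}>\kappa^{N+2}\}.
\end{align*}

\begin{lemma}\label{Errors}
Let $r\geq2$, let $\kappa$ be small, and let $\theta_0>0$. For balls with any common centre such that $B_{r+1}\subset\Omega$ and $\dist(B_{r+1},\partial\Omega)\geq\max\{\theta_0r/2,\kappa^{-2}\}$, we have
\begin{align*}
\int_{B_r}|f||\nabla u|&\leq C\int_{B_{r+1}}(\Phi e^{-\gamma d}+\Phi^2),\\
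\int_{B_r}\xi_+&\leq C\int_{B_{r+1}}(\kappa^{1/4}e^{-\gamma d}+\Phi^2)+C|\mathcal N_\kappa\cap B_{r+1}|,\\
\int_{B_{r+1}}e^{-\gamma d}&\leq C\mu(B_{4r})+C(\theta_0).
\end{align*}
\end{lemma}
\begin{proof}
We have $F(y)+\|f\|_{L^2(B_2(y))}\leq C\Phi(y)$. By \eqref{E1} and \eqref{Wells}, $\|\nabla u\|_{L^2(B_1(y))}\leq C(e^{-\gamma d(y)}+\Phi(y))$. Integrating over $y\in B_{r+1}$ gives the first inequality. The integral $\int_{B_1(y)}\xi_+$ is at most $Ce^{-2\gamma d(y)}+C\Phi(y)^2$. For $y\notin\mathcal N_\kappa$ it is also at most $C\sqrt\kappa$, by Lemma \ref{Modica}. This gives the second inequality. For the third, note that $T\cap B_{3r}$ is covered by at most $C\mu(B_{4r})$ unit balls. The rest of $T\cup\partial\Omega$ is at distance at least $\min\{1,\theta_0/2\}r$ from $B_{r+1}$.
\end{proof}

\section{Regularity}\label{sec:regularity}
In this section we prove Theorem \ref{Allard}. We rescale and put $R=1/\e$. Condition (3) becomes
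\begin{align}\label{Rescaled}
|f|\leq\frac\delta R+\zeta(1+|\nabla u|)^{1-\frac2q},\qquad\|\zeta\|_{L^q(B_R)}\leq\delta R^{-\alpha}.
\end{align}
The earlier sections will be applied on smaller concentric balls. Define $s_0$ by $\frac1{s_0}=\frac1q+\frac1{2N}(1-\frac2q)$. Then $s_0\geq2$ and $s_0>\frac N2$. The first lemma is the bootstrap of \cite[Theorem 3.2]{NW24}.

\begin{lemma}\label{Bootstrap}
Let $w\in W^{1,2}(B_1)$ satisfy $|\Delta w|\leq\psi(1+|\nabla w|)^{1-2/q}$ and $\|w\|_{L^\infty}+\|\psi\|_{L^q}\leq P$. Then
\begin{align*}
\|\nabla w\|_{L^{2N}(B_{3/4})}\leq C(P),\qquad\|\Delta w\|_{L^{s_0}(B_{3/4})}\leq C(P)\|\psi\|_{L^q}.
\end{align*}
If $q>N$, then $|\nabla w|\leq C(P)$ in $B_{3/4}$.
\end{lemma}
\begin{proof}
Caccioppoli's inequality bounds $\nabla w$ in $L^2_{loc}$. A bound for $\nabla w$ in $L^s_{loc}$, $s\geq2$, gives a bound for $\Delta w$ in $L^{s'}_{loc}$, where $\frac1{s'}=\frac1q+\frac1s(1-\frac2q)$. By the $W^{2,s'}$ estimate and Sobolev embedding, we may then lower $\frac1s$ by any amount less than $\frac2{qs}-\frac1q+\frac1N$. This gain is at least $\frac{q-n}{qN}$ while $s\leq2N$. If $q>N$, it is always at least $\frac1N-\frac1q>0$. So finitely many steps suffice.
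\end{proof}

Applying the lemma to $u$ gives, for $B_3(y)\subset B_R$,
\begin{align}\label{fLocal}
\|f\|_{L^{s_0}(B_2(y))}\leq\frac{C\delta}R+C\|\zeta\|_{L^q(B_3(y))}\leq C\delta R^{-\alpha}.
\end{align}
On $\Omega=B_{R-5}$ we therefore have
\begin{align}\label{PhiBound}
\Phi\leq\frac{C\delta}R+\Phi_1,\qquad\|\Phi_1\|_{L^q}\leq C\delta R^{-\alpha}.
\end{align}
Fix a small $\theta_0>0$ and $\widetilde\Theta$ with $(1-2\theta_0)^{-n}\Theta<\widetilde\Theta<\Theta_n$, and put $r_0=(1-2\theta_0)R$.

\begin{lemma}\label{AllScales}
If $\delta$ and $\e_0$ are small, then $\mu(B_r(y))\leq\widetilde\Theta\sigma\omega_nr^n$ for all $y\in B_{\theta_0R}$ and $2\leq r\leq r_0$.
\end{lemma}
\begin{proof}
All balls in this proof are centred at $y$. Let $m^*=\sup_{2\leq r\leq r_0}r^{-n}\mu(B_r)$ and $\kappa=R^{-\alpha/(2N+2)}$. By \eqref{fLocal}, $\mathcal N_\kappa$ does not meet $B_{r_0+1}$. By Lemma \ref{Errors} and the total energy bound, $\int_{B_{r+1}}e^{-\gamma d}\leq C(1+m^*)r^n$. H\"older's inequality and \eqref{PhiBound} give
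\begin{align*}
\int_{B_{r+1}}\Phi e^{-\gamma d}\leq C\delta(1+m^*)r^{n-1}\left(\frac rR\right)^\alpha,\qquad\int_{B_{r+1}}\Phi^2\leq C\delta^2r^{n-1}\left(\frac rR\right)^{2\alpha}.
\end{align*}
Integrating \eqref{Mono} up to $r_0$ and using Lemma \ref{Errors}, we obtain
\begin{align*}
m^*\leq r_0^{-n}\mu(B_{r_0})+C(1+m^*)(\delta+\kappa^{1/4}\log R).
\end{align*}
The last factor is as small as we wish, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Allard}]
Now take $\Omega=B_{\theta_0R}$. By Lemma \ref{AllScales}, conditions \eqref{H1} and \eqref{H2} hold with $\widetilde\Theta$ and $G=10/\rho$. By \eqref{PhiBound} and $\#X\leq CR^n$, we have $\sum_XF^q\leq CR^{n-q}$. So Theorem \ref{Core} gives
\begin{align}\label{LambdaSum}
\sum_{X\cap B_{\theta_0R/2}}\lambda^q\leq CR^{n-q}.
\end{align}
In particular $\lambda\leq CR^{-\alpha}$ on this set, and all its points are good. By H\"older's inequality, $I_s(x)\leq C(s/R)^\alpha$ for $x\in X\cap B_{\theta_0R/4}$ and $s\leq cR$. If $\theta$ is small, Lemma \ref{TwoPoint} and \eqref{Graph} give, for distinct $y_1,y_2\in\Sigma\cap B_{4\theta R}$,
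\begin{align}\label{Holder}
|\nu(y_1)-\nu(y_2)|+\frac{|\nu(y_1)\cdot(y_2-y_1)|}{|y_2-y_1|}\leq C\left(\frac{|y_1-y_2|}R\right)^\alpha.
\end{align}

\emph{Proof of (a).} By \eqref{E1}, \eqref{Wells} and \eqref{fLocal},
\begin{align}\label{SupWells}
\big|1-|u|\big|\leq Ce^{-\gamma d}+CR^{-\alpha}.
\end{align}
Hence $d(0)\leq C$, and $\Sigma$ contains a point at bounded distance from the origin. Rotate so that $\nu=e_N$ at that point. By \eqref{Holder}, $\Sigma\cap B_{4\theta R}$ lies in a Lipschitz graph with small slope. It is also a relatively closed smooth hypersurface. So it is the graph of a function $h$ whose domain contains $B^n_{2\theta R}$. By \eqref{Graph} and \eqref{LambdaSum}, $\int|\nabla^2h|^q\leq CR^{n-q}$.

Let $y\in R\mathcal C$, let $z=(y_N-h(y'))/\sqrt{1+|\nabla h(y')|^2}$, and choose $x\in X$ within distance $1$ of $(y',h(y'))$. Then $|y-x|\leq2|z|+1$, and $|z-\ell_x(y)|\leq CR^{-\alpha}(1+|z|)$ by \eqref{Graph}. Let $D$ be as in Lemma \ref{OneSheet}. If $|z|\leq D/4$, that lemma, \eqref{E1} and \eqref{fLocal} give $|u(y)-g(z)|\leq CR^{-\alpha}$. If $|z|>D/4$, then $d(y)\geq cR^{\alpha/(n+3)}$, because $T\cap B_{3\theta R}$ lies within distance $L$ of $\Sigma$. The same bound then follows from \eqref{SupWells}, since $v(y)$ has the sign of $z$. Scaling back proves (a).

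\emph{Proof of (b).} Put $\iota=\Lambda R^{-\alpha}\leq\delta$. Let $y\in R\mathcal C$ with $|u(y)|\leq t_0$. By (a), there is $x\in X$ at bounded distance from $y$. In $B_3(y)$ we have $g'\circ\ell_x\geq c$, and $\phi=u-g\circ\ell_x$ satisfies
\begin{align}\label{phiEq}
|\phi|\leq CR^{-\alpha},\qquad|\Delta\phi|\leq C(R^{-\alpha}+\zeta)(1+|\nabla\phi|)^{1-\frac2q}.
\end{align}
Let $r_y$ be the supremum of the radii $r\leq1$ with $\int_{B_r(y)}\zeta^q>\iota^qr$, and let $r_y=0$ if there are none. By \eqref{Rescaled}, $r_y\leq\delta^q$.

\begin{claim}
For each $r\in(r_y,1]$ there is an affine function $l_r$ with $|\nabla l_r|\leq C\iota$ and $|\phi-l_r|\leq C\iota r^{1+\alpha}$ in $B_r(y)$.
\end{claim}
\begin{proof}[Proof of Claim]
It suffices to treat the radii $r=\vartheta^j$ for a small constant $\vartheta$. Start with $l_1=0$. Suppose $|\phi-l_r|\leq P\iota r^{1+\alpha}$ in $B_r(y)$, with $|\nabla l_r|\leq1$ and $P\iota\leq1$. Then $w=r^{-1}(\phi-l_r)(y+r\,\cdot)$ satisfies the hypotheses of Lemma \ref{Bootstrap}, with
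\begin{align*}
\|\psi\|_{L^q(B_1)}\leq CrR^{-\alpha}+Cr^{1-N/q}\|\zeta\|_{L^q(B_r(y))}\leq C\iota r^\alpha.
\end{align*}
Since $s_0>N/2$, the function $w$ differs in $B_{3/4}$ from a harmonic function by at most $C\iota r^\alpha$. So in $B_\vartheta$ it differs by at most $C(P\vartheta^2+1)\iota r^\alpha$ from an affine function with slope at most $CP\iota r^\alpha$. Choose $\vartheta$ small and then $P$ large, so that $C(P\vartheta^2+1)\leq P\vartheta^{1+\alpha}$. The changes of slope sum to at most $CP\iota$. So the induction closes if $\delta$ is small.
\end{proof}

If $r_y>0$, the claim shows that the oscillation of $u$ on $B_{5r_y}(y)$ is at most $Cr_y$. By Vitali's lemma, the points with $r_y>0$ are covered by balls $B_{5r_i}(y_i)$ with $r_i=r_{y_i}$ and the balls $B_{r_i}(y_i)$ disjoint. Hence the values of $u$ at these points form a set of outer measure at most
\begin{align*}
C\sum_ir_i\leq C\iota^{-q}\int\zeta^q\leq C\Lambda^{-q}.
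\end{align*}

Let $t\in[-t_0,t_0]$ be any other value. At each point $y$ of $\{u=t\}\cap R\mathcal C$ the claim holds for all $r\in(0,1]$. So $\phi$ is differentiable at $y$, with $|\nabla\phi(y)|\leq C\iota$, and therefore $\partial_Nu(y)>0$. It follows that a vertical segment of $R\mathcal C$ meets the level set at most once. By (a) it meets it exactly once. So the level set is the graph of a differentiable function, whose normal has the direction of
\begin{align*}
\nabla\ell_x+\frac{\nabla\phi}{g'\circ\ell_x}.
\end{align*}
Consider two of its points $y_1,y_2$. If $|y_1-y_2|\leq\frac14$, we use the same $x$ for both. The claim gives $|\nabla\phi(y_1)-\nabla\phi(y_2)|\leq C\iota|y_1-y_2|^\alpha$, so the normals differ by at most $C\iota|y_1-y_2|^\alpha$. If $|y_1-y_2|>\frac14$, the same bound follows from \eqref{Graph} and \eqref{Holder}. Scaling back proves (b).

\emph{Proof of (c).} If $q>N$, then \eqref{phiEq} and Lemma \ref{Bootstrap} give $\|\phi\|_{W^{2,q}(B_1(y))}\leq CR^{-\alpha}$. So $\phi$ satisfies a bound of the same form in $C^{1,1-N/q}(B_1(y))$. The preceding paragraph now applies to every level, with exponent $1-N/q<\alpha$.
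\end{proof}

\begin{remark}\label{Exceptional}
Let $q<N$ and $u(y)=g(y_N)+r\psi(y/r)$, where $\psi\in C_c^\infty(B_1)$ is chosen so that $\{y_N+\psi=0\}$ has a regular compact component. Then $\int|f|^q\leq Cr^{N-q}$. For small $r$, the hypotheses of Theorem \ref{Allard} hold after rescaling, with any $\Theta\in(1,\Theta_n)$. However, the levels near $0$ are not graphs.
\end{remark}

\section{The Willmore energy}\label{sec:willmore}
In this section we prove Theorem \ref{Willmore}. We verify \eqref{H2} by Simon's proof \cite{Sim93} of the Li--Yau inequality. This argument was used for phase fields in \cite{DLW17}.

\begin{proof}[Proof of Theorem \ref{Willmore}]
The statement is scale invariant, so let $\e=1$. Here $n=q=2$ and $\int f^2\leq32\pi\sigma$. The function $w=(|u|-1)_+$ lies in $W^{1,2}(\R^3)$ and satisfies $-\Delta w+4w\leq|f|$. The Green's function of $-\Delta+4$ lies in $L^2(\R^3)$. So $|u|\leq c_0$ for a universal constant $c_0$.

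Fix any centre and take it as the origin. Apply Lemma \ref{Errors} in $\R^3$ with $\kappa=r^{-1/16}$. We have $\int\Phi^2\leq C\int f^2$, and $|\mathcal N_\kappa|\leq C\kappa^{-16}$ by Chebyshev's inequality. So for large $r$
\begin{align*}
\int_{B_r}\xi_+\leq Cr^{-1/64}\mu(B_{4r})+Cr.
\end{align*}
Integrate \eqref{Mono} from $r$ to $\infty$ and use $\mu(\R^3)<\infty$. This gives
\begin{align*}
\frac{\mu(B_r)}{r^2}&=\int_r^\infty\varrho^{-3}\int_{B_\varrho}\xi\,d\varrho+\int_{\R^3\setminus B_r}\left(\frac{(y\cdot\nabla u)f}{2|y|^2}-\frac{(y\cdot\nabla u)^2}{|y|^4}\right)\\
&\quad+\frac1{2r^2}\int_{B_r}(y\cdot\nabla u)f.
\end{align*}
The integrand over $\R^3\setminus B_r$ is at most $f^2/16$. Put $m^*=\sup_{r\geq r_1}r^{-2}\mu(B_r)<\infty$, where $r_1$ is a large universal constant. For $r\geq r_1$ we obtain
\begin{align}\label{LiYau}
\frac{\mu(B_r)}{r^2}\leq\left(2-\frac\delta{4\pi}\right)\sigma\pi+C(1+m^*)r^{-1/64}+\frac1{2r}\int_{B_r}|f||\nabla u|.
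\end{align}
The last term is at most $C\sqrt{m^*}$. Hence $m^*\leq C$, which gives \eqref{H1}.

Now take $\Omega=B_R$ and $\Theta=2-\frac\delta{8\pi}<\Theta_2$, and construct $X$. Let $\Psi=e^{-\gamma|\cdot|}*\Phi$, with $\Phi$ still defined on $\R^3$. Then $\sum_X\Psi^2\leq C\int f^2$. For $x\in X$ and $L\leq r\leq\rho(x)/10$, Lemma \ref{Errors} gives
\begin{align*}
\int_{B_r(x)}|f||\nabla u|\leq C+C\sum_{X\cap B_{3r}(x)}\Psi\leq C+Cr^2M\Psi(x).
\end{align*}
By \eqref{LiYau}, condition \eqref{H2} therefore holds with $K=K(\delta)$ and
\begin{align*}
G=\min\{1,\ C(\delta)M\Psi+10/\rho\}.
\end{align*}
Since $M$ is bounded on $\ell^2(X)$ and $\#X\leq C\mu(\R^3)$, we have
\begin{align*}
R^{-2}\|G\|^2\leq C(\delta)\int f^2+CR^{-2}\mu(\R^3).
\end{align*}
Insert this in \eqref{CoreIntegral} and let $R\to\infty$.
\end{proof}

\end{document}
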